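\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\tP}{\tilde{\mathbb{P}}}
\newcommand{\tE}{\tilde{\mathbb{E}}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
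\newcommand{\les}{\lesssim}
\newcommand{\nueff}{\nu_{\mathrm{eff}}}

\begin{document}

\title{Large deviations of the KPZ equation in dimensions three and higher,\\ up to the critical coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a full large deviation principle for the diffusively rescaled KPZ equation in $d\geq3$, at every fixed coupling constant below the weak disorder threshold. The speed is $\eps^{-(d-2/(p-1))+o(1)}$, where $p$ is the smaller of $2$ and the critical moment exponent of the partition function. The cost of a profile $h$ is proportional to the integral of $(\partial_th-\frac12\Delta h-\frac12|\nabla h|^2)_-^{p/(p-1)}$. In the $L^2$ region this is a one-sided form of the Gaussian weak noise action, with the Edwards-Wilkinson effective variance. Beyond that region, both the speed and the power in the action depend on the coupling constant.
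\end{abstract}

\section{Introduction}

\subsection{The main result}

Let $d\geq 3$, let $\dot W$ be a space-time white noise, and fix an even function $0\le\varphi\in C_c^\infty(\R^d)$ that is not identically zero. After a change of scale, $\varphi$ is supported in $\{|x|\le 1/2\}$. Put
\[
V(t,x)=\int_{\R^d}\varphi(x-y)\dot W(t,y)dy,\qquad R=\varphi*\varphi .
\]
For $\beta>0$, let $u$ be the It\^o solution of
\begin{equation}\label{e.she}
\partial_tu=\tfrac12\Delta u+\beta Vu,\qquad u(0,\cdot)\equiv1 .
\end{equation}
Then $\log u$ solves the KPZ equation $\partial_th=\frac12\Delta h+\frac12|\nabla h|^2+\beta V-\frac12\beta^2R(0)$. We keep $\beta$ fixed, set
\[
u_\eps(t,x)=u(t/\eps^2,x/\eps),\qquad (t,x)\in\Lambda=(0,1)\times\R^d,
\]
and ask for the probability that the height $\log u_\eps$ follows a prescribed macroscopic profile.

The variable $u(t,x)$ has the law of the polymer partition function
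\[
Z_t=\bE_0\Big[\exp\Big\{\beta\int_0^tV(s,B_s)ds-\tfrac12\beta^2R(0)t\Big\}\Big],
\]
where $B$ is a Brownian motion started at the origin. There is a $\beta_c\in(0,\infty)$ such that the martingale $Z_t$ is uniformly integrable, with a limit $Z_\infty>0$, if $\beta<\beta_c$, and tends to zero if $\beta>\beta_c$; see \cite{MSZ,CNN}. Let $\beta_{L^2}\le\beta_c$ be the threshold for its boundedness in $L^2$, and define
\[
p_*=\sup\{q\ge1:\ \sup\nolimits_t\E Z_t^q<\infty\},\qquad p=\min(p_*,2),\qquad p'=\frac p{p-1}.
\]
We will see that $p>1+2/d$ for all $\beta<\beta_c$, that $p=2$ if $\beta<\beta_{L^2}$, and that $p<2$ if $\beta>\beta_{L^2}$.

Since $u_\eps$ oscillates on the scale $\eps$, we record it through its empirical measure. Let $\cY$ be the set of measures $\pi=dt\,dx\,\pi_{t,x}(dy)$ on $\Lambda\times[0,\infty]$ in which each $\pi_{t,x}$ is a probability measure. The maps $\pi\mapsto\int g(t,x)\ff(y)d\pi$, with $g\in L^1(\Lambda)$ and $\ff\in C([0,\infty])$, make $\cY$ a compact metrizable space. We set
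\[
\pi_\eps=dt\,dx\,\delta_{u_\eps(t,x)},\qquad \pi^h=dt\,dx\,\mathrm{Law}\big(e^{h(t,x)}Z_\infty\big),
\]
the latter for measurable $h:\Lambda\to[-\infty,\infty]$. Thus $\pi^h$ describes a surface in local equilibrium around the profile $h$.

For $h$ smooth on $[0,1]\times\R^d$ with $h(0,\cdot)=0$, the rate function is
\begin{equation}\label{e.smooth}
I(\pi^h)=\frac1{p'}\int_\Lambda\Big(\partial_th-\frac12\Delta h-\frac12|\nabla h|^2\Big)_-^{p'}dt\,dx,\qquad r_-=\max(-r,0).
\end{equation}
The general definition is as follows. Let $\cJ(f)=\frac1{p'}\int_\Lambda f^{p'}$. Given a bounded $w\ge0$ on $\Lambda$, extend it by $1$ to $t\le0$, and put
\[
I_0(w)=\inf\big\{\cJ(f):\ f\ge0,\ \ (\partial_t-\tfrac12\Delta+f\1_\Lambda)w\ge0\ \text{ as a distribution on }(-\infty,1)\times\R^d\big\}.
\]
We define $I(\pi^h)=\sup_{A\ge1}I_0(e^h\wedge A)$, and $I(\pi)=\infty$ if $\pi$ is not of the form $\pi^h$. For smooth $h$, this reduces to \eqref{e.smooth} by the chain rule and Kato's inequality.

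\begin{theorem}\label{t.main}
Let $d\ge3$ and $0<\beta<\beta_c$. There are numbers
\begin{equation}\label{e.speed}
N_\eps=\eps^{-\left(d-\frac2{p-1}\right)+o(1)}
\end{equation}
such that $\pi_\eps$ satisfies the large deviation principle with speed $N_\eps$ and rate function $I$. That is, $I$ is lower semicontinuous and, for every Borel set $E\subset\cY$,
\[
-\inf_{E^\circ}I\le\liminf_{\eps\to0}\frac{\log\Pb[\pi_\eps\in E]}{N_\eps}\le\limsup_{\eps\to0}\frac{\log\Pb[\pi_\eps\in E]}{N_\eps}\le-\inf_{\overline E}I .
\]
If $\beta<\beta_{L^2}$, then $p'=2$ and one can take
\begin{equation}\label{e.nu}
N_\eps=\frac{\eps^{-(d-2)}}{\beta^2\nueff^2},\qquad \nueff^2=\int_{\R^d}R(x)\,\bE_0\Big[\exp\Big\{\frac{\beta^2}2\int_0^\infty R(x+B_s)ds\Big\}\Big]dx .
\end{equation}
If $\beta_{L^2}<\beta<\beta_c$, then $2<p'<1+d/2$ and $0<d-2/(p-1)<d-2$.
\end{theorem}

In general, $N_\eps$ is defined in Section~\ref{s.scales} through a Laplace transform. We do not evaluate the factor $\eps^{o(1)}$ for $\beta\ge\beta_{L^2}$, and we do not treat $\beta=\beta_c$.

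The contraction principle now gives the large deviations of all the averages $\int_\Lambda g\,\ff(u_\eps)$. Their two tails are on different scales. Suppose that $g\in C_c(\Lambda)$ is a probability density and $\ff\in C([0,\infty])$ is strictly increasing. If $\ff(0)<r<\E\ff(Z_\infty)<r'<\ff(\infty)$, then
\[
-\log\Pb\Big[\int_\Lambda g\,\ff(u_\eps)\le r\Big]\asymp N_\eps,\qquad -\log\Pb\Big[\int_\Lambda g\,\ff(u_\eps)\ge r'\Big]=o(N_\eps).
\]
Indeed, $I(\pi^h)=0$ forces $h\ge0$ by the maximum principle, the profiles $-Ct\chi(x)$ with $\chi\in C_c^\infty$ have a finite cost, and the profiles $Ct$ with $C>0$ cost nothing.

\subsection{The context}

For small $\beta$, the fluctuations of $\log u_\eps$ around its mean are of order $\eps^{(d-2)/2}$ as a distribution, and converge to the Edwards-Wilkinson equation. This is due to Magnen and Unterberger \cite{MU} and to Dunlap, Gu, Ryzhik and Zeitouni \cite{DGRZ}. The latter paper, which is our starting point, treats the model \eqref{e.she} and general observables $\ff(u_\eps)$, and obtains the variance $\nueff^2$; see \cite{GRZ} for $u_\eps$ itself. Cosco, Nakajima and Nakashima \cite{CNN} extended the Gaussian limit to all $\beta<\beta_{L^2}$ and proved the law of large numbers for all $\beta<\beta_c$. Lygkonis and Zygouras \cite{LZ} covered the $L^2$ region on the lattice.

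The finer results beyond $\beta_{L^2}$ concern lattice polymers. Junk \cite{J1} proved that $p_*\ge1+2/d$ and expressed the fluctuation exponent in terms of $p_*$. Junk and Lacoin \cite{JL1} showed that the tail of $Z_\infty$ is of order $y^{-p_*}$. Local limit theorems are in \cite{J2,JL2}. On the lattice, $\beta_{L^2}<\beta_c$ in every dimension $d\ge3$ \cite{BT,BS1,BS2}, and the same is expected for \eqref{e.she}, see \cite{CNN}. Theorem~\ref{t.main} does not depend on this inequality. We verify it for $d\ge5$ in Appendix~\ref{s.gap}, to show that the last case of the theorem does occur.

Large deviations of driven diffusive systems are the subject of macroscopic fluctuation theory \cite{MFT}, known for the KPZ equation as weak noise theory. In $d=1$, with a noise strength that tends to zero, it was made rigorous by Lin and Tsai \cite{LT}. In the physics literature, Meerson, Sasorov and Vilenkin \cite{MSV} studied the height at one point in $d>2$ as $\beta\to0$, and Le Doussal \cite{LD} recently derived a renormalized weak noise theory in $d=2$ by a diagrammatic argument. Related results for particle systems are the theorem of Quastel and Yau \cite{QY} on three-dimensional lattice gases, and the one-sided Jensen-Varadhan functional \cite{V}. These rely on explicit invariant measures, which \eqref{e.she} lacks. We are not aware of an earlier large deviation principle for \eqref{e.she} in this scaling, at any fixed $\beta$.

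\subsection{Connection to the Edwards-Wilkinson limit}

The discussion in this subsection is informal. The central limit theorem suggests that, on large scales, the height obeys the KPZ equation with the small noise $\eps^{(d-2)/2}\beta\nueff\dot W$. The Freidlin-Wentzell rule then predicts the speed \eqref{e.nu} and the action $\frac12\int(\partial_th-\frac12\Delta h-\frac12|\nabla h|^2)^2$. Theorem~\ref{t.main} confirms this for a downward forcing when $\beta<\beta_{L^2}$. Even there, the optimal strategy is not a deterministic shift of $\dot W$, which would give $\int R$ in place of $\nueff^2$.

The prediction fails for an upward forcing at every $\beta$, and in both directions when $\beta>\beta_{L^2}$. The reason is that the noise produces localized bursts of mass $y$ at a rate close to $y^{-p_*}$ per unit of space-time volume. A few very large bursts raise the whole surface, each at a cost of order $\log(1/\eps)$. In the other direction, suppressing all bursts larger than $1/\rho$ costs $\rho^{p_*}$ per unit volume, and removes mass at the rate $\rho^{p_*-1}$. When $p_*<2$, this is cheaper than a Gaussian fluctuation. A killing rate $\eps^2f$ then requires $\rho^{p-1}=\eps^2f$ and costs $(\eps^2f)^{p'}$ per unit volume. Multiplying by the volume $\eps^{-d-2}$ gives \eqref{e.smooth} and \eqref{e.speed}.

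\subsection{Notation}

(i) We write $a\les b$ if $a\le Cb$, with $C$ independent of $\eps$ and of the lengths and times involved. The symbol $O(\eps^\infty)$ denotes a quantity smaller than every power of $\eps$.

(ii) $G_t$ is the kernel of $P_t=e^{t\Delta/2}$, and $\Phi$ is the standard normal distribution function.

(iii) $\Pb$, $\E$ and $\|\cdot\|_q$ refer to the noise, and $\F_t$ is its filtration. Relative entropy is denoted by $H(\cdot|\cdot)$.

(iv) $\bP_x$ is the Wiener measure from $x$, and $\bP=\int\bP_xdx$. Under $\bP$, the position at any fixed time has the Lebesgue distribution and is independent of the increments.

(v) Except in Appendix~\ref{s.gap}, we assume $\beta<\beta_c$. We often drop the index $\eps$.

\section{Sketch of the proof}\label{s.sketch}

Define the lower semicontinuous function
\[
\bar I(\pi)=\sup_{U\ni\pi\text{ open}}\ \liminf_{\eps\to0}\,-N^{-1}\log\Pb[\pi_\eps\in U].
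\]
As $\cY$ is compact, the large deviation upper bound holds with $\bar I$ on all closed sets. Theorem~\ref{t.main} is therefore a consequence of the next two statements, which also show that $I=\bar I$.

\begin{proposition}\label{p.upper}
We have $\bar I\ge I$.
\end{proposition}

\begin{proposition}\label{p.lower}
If $U$ is open and $\pi\in U$, then $\liminf N^{-1}\log\Pb[\pi_\eps\in U]\ge-I(\pi)$.
\end{proposition}

A correlation inequality bounds the lower tail of a partition function in terms of the extra mass created by one additional path. In Section~\ref{s.rate}, we show that the Laplace exponent of this mass is asymptotically a power. This gives a sharp estimate over short macroscopic times, uniformly in the initial data, which we iterate in Section~\ref{s.upper}. In Section~\ref{s.lower}, we attain the same cost by tilting the noise independently in mesoscopic blocks and inserting a sparse family of bursts. The remainder of this section collects the tools.

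\subsection{Path integrals and their moments}

For a time interval $J$, paths $B,S$, and a measure $\mu$ on paths indexed by $J$, let
\begin{gather*}
M_J(B)=\exp\Big\{\beta\int_JV(s,B_s)ds-\tfrac12\beta^2R(0)|J|\Big\},\qquad \cR_J(B,S)=\beta^2\int_JR(B_s-S_s)ds,\\
X(\mu)=\int M_J(B)\mu(dB),\qquad Y(\mu,S)=\int M_J(B)\big(e^{\cR_J(B,S)}-1\big)\mu(dB).
\end{gather*}
The mean of $X(\mu)$ is the total mass $|\mu|$. By the Feynman-Kac formula, the solution of \eqref{e.she} with initial data $a$ is $\bE[a(B_0)M_{[0,t]}\,|\,B_t=x]$. By the Cameron-Martin theorem, weighting $\Pb$ by $M_J(S)$ multiplies each $M_J(B)$ by $e^{\cR_J(B,S)}$. In particular,
\begin{equation}\label{e.CM}
\E\big[M_J(S)F(X(\mu))\big]=\E\big[F(X(\mu)+Y(\mu,S))\big].
\end{equation}
This is the familiar spine description of the size-biased law, see \cite{Bi,MSZ}.

\begin{proposition}\label{p.mom}
(i) We have $p_*>1+2/d$. Moreover, $p_*>2$ if $\beta<\beta_{L^2}$, and $p_*<2$ if $\beta>\beta_{L^2}$.

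(ii) Let $1+2/d<q\le2$ and $q<p_*$. Suppose that $\mu$ has a density with respect to $\bP$, or to $\bP$ conditioned on one or both endpoints, that depends only on the endpoints and on the path during $r$ unit time intervals. Then $\|X(\mu)\|_q\le C_{q,r}|\mu|$.

(iii) Let $q>p_*$, let $D$ be a cube of side $\ell$, and let $X=\int_D\bE_x[M_{[0,T]}]dx$. If $y$ is large, $T\le\ell^2$ and $\min(T,\ell)\ge\log^2y$, then $\Pb[X>y]\ge c_q\min(1,T\ell^dy^{-q})$.
\end{proposition}

These are continuum versions of lattice results from \cite{J1,J2,JL1,JL2}. They are proved in Appendix~\ref{s.mom}. We fix $q_0\in(1+2/d,p)$ and $0<\gamma<\min(1,d(q_0-1)/2-1)$, and call $q$ \emph{admissible} if $q_0\le q\le2$ and $q<p_*$.

\subsection{Monotonicity}

A random variable is \emph{increasing} if it does not decrease when a non-negative function is added to $\dot W$. Since $\varphi\ge0$, both $X(\mu)$ and $Y(\mu,S)$ are increasing. The Harris inequality states that increasing variables are non-negatively correlated. For white noise, it follows from the case of independent variables by conditioning on the integrals of $\dot W$ over small cubes.

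\begin{lemma}\label{l.harris}
(i) If $X,X'\ge0$ are increasing and integrable, and $X''=X+X'$, then
\[
\E|X-\E X|\le\E|X''-\E X''|,\qquad \E e^{-(X-\E X)}\le\E e^{-(X''-\E X'')}.
\]
(ii) For a finite measure $\mu$ and $X=X(\mu)$,
\begin{equation}\label{e.janson}
\log\E e^{-(X-\E X)}\le\int_0^1\int\E\big[1-e^{-\theta Y(\mu,S)}\big]\mu(dS)d\theta .
\end{equation}
\end{lemma}

\begin{proof}
Let $\sigma=\mathrm{sign}(X-\E X)$, which is increasing. Then
\[
\E|X-\E X|=\mathrm{Cov}(X,\sigma)\le\mathrm{Cov}(X'',\sigma)\le\E|X''-\E X''|.
\]
Also, $\E e^{-X''}\ge\E e^{-X}\,\E e^{-X'}\ge e^{-\E X'}\E e^{-X}$. For (ii), \eqref{e.CM} and the Harris inequality give
\[
-\frac d{d\theta}\log\E e^{-\theta X}=\int\frac{\E[e^{-\theta X}e^{-\theta Y(\mu,S)}]}{\E e^{-\theta X}}\mu(dS)\ge\int\E e^{-\theta Y(\mu,S)}\mu(dS),
\]
and we integrate in $\theta$.
\end{proof}

Part (ii) is modeled on the proof of Janson's inequality for random graphs \cite{Ja}. Part (i) gives the following uniform form of diffusivity, by an argument in the spirit of \cite{La}.

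\begin{lemma}\label{l.homog}
As $t\to\infty$, we have $\sup_{0\le a\le1}\big\|\bE_0[M_{[0,t]}a(B_t)]-Z_\infty P_ta(0)\big\|_1\to0$.
\end{lemma}

\begin{proof}
Let $X=\bE_0[M_{[0,t]}a(B_t)]$. Lemma~\ref{l.harris}(i), applied to $X$ and $Z_t-X$ given $\F_k$, yields $\|X-\E[X|\F_k]\|_1\le\|Z_t-Z_k\|_1$. Next, $\E[X|\F_k]=\bE_0[M_{[0,k]}P_{t-k}a(B_k)]$ differs from $Z_kP_ta(0)$ by $O(\sqrt{k/(t-k)})$ in $L^1$. Let $t\to\infty$ and then $k\to\infty$.
\end{proof}

\subsection{Convexity and concentration}

Ehrhard's inequality \cite{Eh} says that $\Phi^{-1}$ of the Gaussian measure is concave under Minkowski combinations of convex sets. The conditional expectation of $X(\mu)$ given finitely many Gaussian coordinates is a log-convex function of them. Applying the inequality to its sublevel sets and passing to the limit, we find that
\begin{equation}\label{e.ehrhard}
r\mapsto\Phi^{-1}\big(\Pb[\log X(\mu)\le r]\big)\quad\text{is concave.}
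\end{equation}
See \cite{PV} for the use of this concavity in deviation bounds.

Finally, let space-time be divided into cells, and suppose that the noises in different cells are independent under a law $\Q\ll\Pb$. Let $\mu_c$ be the restriction of $\mu$ to the paths whose graph comes within spatial distance $1$ of the cell $c$. If $\mathcal G$ is generated by the noise outside a family $\mathcal C$ of cells, then for $1<q\le2$,
\begin{equation}\label{e.vbe}
\E_\Q\big|X(\mu)-\E_\Q[X(\mu)|\mathcal G]\big|^q\le8\sum_{c\in\mathcal C}\E_\Q X(\mu_c)^q .
\end{equation}
To see this, reveal the cells of $\mathcal C$ one at a time. Since $X(\mu-\mu_c)$ does not depend on the noise in $c$, the martingale difference $\delta_c$ has $L^q(\Q)$ norm at most twice that of $X(\mu_c)$. Now use the inequality $\E_\Q|\sum\delta_c|^q\le2\sum\E_\Q|\delta_c|^q$ of von Bahr and Esseen \cite{vBE}.

\section{The effective killing rate}\label{s.rate}

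Let $\tP=\bP_0(dS)\otimes\Pb$. For an integer $L$, take $J=[0,L]$ and define
\[
Y_L=Y(\bP,S),\qquad \psi_L(\lambda)=\frac1L\tE\big[1-e^{-\lambda Y_L}\big].
\]
The law of $Y_L$ given $S$ depends only on the increments of $S$. We will see that $\psi_L(\lambda)$ is the rate at which mass is lost when it is penalized with strength $\lambda$.

\subsection{Fractional moments}

Write $r_i=\cR_{[i,i+1]}(B,S)$. For $i\le j$, let $\omega_{ij}$ be the sum of $\prod_{k\in E}(e^{r_k}-1)$ over the sets of integers $E$ with minimum $i$ and maximum $j$. Explicitly,
\[
\omega_{ii}=e^{r_i}-1,\qquad \omega_{ij}=(e^{r_i}-1)e^{r_{i+1}+\dots+r_{j-1}}(e^{r_j}-1)\quad(i<j).
\]
For integers $k<n$, we have $e^{\cR_{[k,n]}}-1=\sum_{k\le i\le j<n}\omega_{ij}$.

\begin{lemma}\label{l.frac}
For admissible $q$ and any interval $J\supset[i+1,j]$,
\[
\tE\Big(\int\omega_{ij}M_J\,d\bP\Big)^{q-1}\le C_q(1+j-i)^{-d(q-1)/2}.
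\]
In particular, $\psi_L(\lambda)\les C_q\lambda^{q-1}$, uniformly in $L$.
\end{lemma}

\begin{proof}
We have $r_i\les1$ and $\int r_id\bP=\beta^2\int R$, so the case $j\le i+1$ follows from Jensen's inequality. Let $j>i+1$. As $q-1\le1$, Jensen's inequality also allows us to take $J=[i+1,j]$. Put
\[
Y'=\int(e^{r_i}-1)(e^{r_j}-1)M_J\,d\bP .
\]
This does not depend on $S$ in the interior of $J$. By Proposition~\ref{p.mom}(ii),
\[
\|Y'\|_q\les\int r_ir_jd\bP\les(j-i)^{-d/2},
\]
uniformly in $S$. By the Cameron-Martin theorem, the quantity to be estimated is $\tE[M_J(S)(Y')^{q-1}]$. Averaging over $S$ in the interior of $J$ replaces $M_J(S)$ by a bridge partition function $\cZ$. H\"older's inequality gives $\E[\cZ(Y')^{q-1}]\le\|\cZ\|_q\|Y'\|_q^{q-1}$, and $\|\cZ\|_q\les1$.

The last claim follows because $1-e^{-x}$ is subadditive and at most $x^{q-1}$.
\end{proof}

\subsection{The choice of scales}\label{s.scales}

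\begin{proposition}\label{p.scales}
There are integers $L=L_\eps$, numbers $\rho=\rho_\eps$, and admissible $q=q_\eps$ such that
\begin{equation}\label{e.scales}
\log^3(1/\eps)\le L=\eps^{-o(1)},\qquad \rho=\eps^{2/(p-1)+o(1)},\qquad C_q\rho^{q-1}L^{-\gamma}=o(\eps^2),
\end{equation}
where $C_q$ is the constant in Lemma~\ref{l.frac}, and
\begin{equation}\label{e.rv}
\eps^{-2}\psi_L(\theta\rho)\to\theta^{p-1},\quad\text{locally uniformly in }\theta\ge0 .
\end{equation}
If $p_*>2$, one can take $\rho=\eps^2/(\beta^2\nueff^2)$.
\end{proposition}

The speed in Theorem~\ref{t.main} is
\[
N_\eps=\rho_\eps\,\eps^{-d}.
\]
Call a path \emph{tame} on an interval of length $L$ if its range has diameter at most $L^2$. Let $Y_L^\circ$ be defined like $Y_L$, with the added indicator that both $B$ and $S$ are tame. A path fails to be tame with probability $\les e^{-cL^3}$, and $\cR_{[0,L]}\les L$. Also, $\cR_{[0,L]}$ vanishes unless $B$ comes within distance $1$ of $S$. Hence
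\begin{equation}\label{e.tame}
\tE[Y_L-Y_L^\circ]=O(\eps^\infty)\quad\text{if }L\ge\log^3(1/\eps).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{p.scales}]
By monotonicity, it is enough to prove \eqref{e.rv} for each fixed $\theta>0$. Let $D$ be a cube of side $L^3$ and volume $m=L^{3d}$. Put $\mu=\1_D(B_0)\bP$ on $[0,L]$ and $X=X(\mu)$. By Minkowski's inequality, $\|X\|_q\les m$ for all $q<p_*$. By \eqref{e.CM}, if $S$ has the law $\mu/m$, then $X+Y(\mu,S)$ has the tail
\[
\cT(y)=m^{-1}\E[X;X>y].
\]
We always have $Y(\mu,S)\le Y_L$. We also have $Y(\mu,S)\ge Y_L^\circ$, unless $S_0$ is within $3L^2$ of $\partial D$. Therefore, for $\delta>0$,
\begin{equation}\label{e.compare}
\tP[Y_L>y]\ge\cT((1+\delta)y)-\Pb[X>\delta y],\qquad \tP[Y_L^\circ>y]\le(1+O(L^{-1}))\cT(y).
\end{equation}

(i) \emph{The case $p_*>2$.} Take $L=\lceil\log^3(1/\eps)\rceil$ and $q_\eps=2$. Differentiating $e^{\cR_{[s,L]}}$ in $s$, we get
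\[
\frac{\tE Y_L}L=\frac{\beta^2}L\int_0^L\int_{\R^d}R(x)\,\bE_0\big[e^{\beta^2\int_0^sR(x+B_{2r})dr}\big]dx\,ds\to\beta^2\nueff^2 .
\]
The limit is finite, as the inner expectation is at most $\E Z_\infty^2$. For $2<q<\min(p_*,3)$, \eqref{e.compare} gives $\tE(Y_L^\circ)^{q-1}\les\E X^q/m\les m^{q-1}$. Since $0\le x-1+e^{-x}\le x^{q-1}$, this and \eqref{e.tame} yield $\psi_L(\lambda)\sim\beta^2\nueff^2\lambda$ for $\lambda\asymp\eps^2$. All the claims follow. From now on, $p=p_*\le2$.

(ii) \emph{The choice of $L$ and $\rho$.} The function $\psi_L$ increases continuously from $0$ to $1/L$, and we define $\rho$ by
\[
\psi_L(\rho)=\eps^2 .
\]
First take $L=\lceil\eps^{-\eta}\rceil$ with a small fixed $\eta>0$. Let $y=\eps^{-s}$ with $s\ge1$ fixed, and let $\bar q>p$ be close to $p$, so that $\bar q-1<(1+q_0)/2$. By \eqref{e.compare} and Proposition~\ref{p.mom}(iii),
\[
\tP[Y_L>y]\ge cLy^{1-\bar q}-C(m/y)^{q_0}\gtrsim Ly^{1-\bar q}.
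\]
Thus $\psi_L(1/y)\gtrsim y^{1-\bar q}$. Together with Lemma~\ref{l.frac}, this shows that $\rho=\eps^{2/(p-1)+o(1)}$ for each fixed small $\eta$. If the admissible $q=q(\eta)$ is close enough to $p$, then $C_q\rho^{q-1}L^{-\gamma}=o(\eps^2)$. Letting $\eta=\eta_\eps\to0$ sufficiently slowly, we obtain \eqref{e.scales}.

(iii) \emph{The tails are locally powers.} In this step, all asymptotics are uniform for $\eps^{-c}\le y,y'\le\eps^{-C}$, where $0<c<C$ are arbitrary constants. Markov's inequality and Proposition~\ref{p.mom}(iii) give $\Pb[X>y]=y^{-p+o(1)}$. Let $\phi$ be the concave function in \eqref{e.ehrhard}, and $n=\log(1/\eps)$. We have just seen that
\[
n^{-1/2}\phi(sn)\to\sqrt{2ps},\qquad s>0 .
\]
By concavity, the one-sided derivatives in $s$ converge too, locally uniformly. So $\phi\phi'\to p$ at $r=\log y$. Since $\Phi'(z)/(1-\Phi(z))\sim z$ as $z\to\infty$, this means that $-\frac d{dr}\log\Pb[X>e^r]\to p$. Hence
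\[
\Pb[X>y']/\Pb[X>y]=(y'/y)^{-p+o(1)}.
\]
We integrate this in $y'$, using the $q_0$-th moment of $X$ for $y'$ beyond a large power of $1/\eps$. The result is $\cT(y)\sim p'y\Pb[X>y]/m$. In particular, $\Pb[X>\delta y]=o(\cT(y))$ for each fixed $\delta$. It now follows from \eqref{e.tame} and \eqref{e.compare} that
\begin{equation}\label{e.tailY}
\tP[Y_L>y]\sim\cT(y)=y^{1-p+o(1)},\qquad \cT(y')/\cT(y)\sim(y'/y)^{1-p+o(1)}.
\end{equation}

(iv) \emph{Proof of \eqref{e.rv}.} We have
\[
L\psi_L(\theta\rho)=\theta\int_0^\infty e^{-\theta s}\,\tP[Y_L>s/\rho]\,ds .
\]
The range $s>1/\eps$ contributes $O(\eps^\infty)$. If $p<2$, the range $s<\rho\eps^{-c}$ contributes $o(\cT(1/\rho))$ for small $c$. By \eqref{e.tailY}, the whole expression is then $(1+o(1))\Gamma(2-p)\theta^{p-1}\cT(1/\rho)$, which proves \eqref{e.rv}.

If $p=2$, then $L\psi_L(\rho)/\cT(1/\rho)\to\infty$, because $\int_0^1ds/s=\infty$. On the other hand,
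\[
L\big|\theta^{-1}\psi_L(\theta\rho)-\psi_L(\rho)\big|\le\int_0^\infty|e^{-\theta s}-e^{-s}|\,\tP[Y_L>s/\rho]\,ds\les\cT(1/\rho),
\]
since the range $s<\rho\eps^{-c}$ now contributes $O(\rho^2\eps^{-2c})$. Again \eqref{e.rv} follows.
\end{proof}

\subsection{The one-step estimate}

Let $\cS_\tau a$ denote the rescaled solution $u_\eps(\tau,\cdot)$ with initial data $u_\eps(0,\cdot)=a$. Let $\mathcal X$ be the set of nondecreasing $1$-Lipschitz functions $\chi$ on $[0,\infty)$ with $\chi(0)=0$. Define
\[
\Gamma_\tau(a,b)=\frac1p\int_0^\tau\int_{\R^d}(P_sa\cdot P_{\tau-s}b)^pdx\,ds .
\]

\begin{proposition}\label{p.step}
Fix $K\ge1$. Uniformly in $\tau\in(0,1]$, $\chi\in\mathcal X$, and measurable $a,b:\R^d\to[0,K]$ with $\int b\le K$, the variable $X=\int b\,\chi(\cS_\tau a)dx$ satisfies
\[
N^{-1}\log\E e^{-N(X-\E X)}\le\Gamma_\tau(a,b)+o(1).
\]
\end{proposition}

\begin{proof}
As $y-\chi(y)$ is nondecreasing, Lemma~\ref{l.harris}(i) reduces the claim to $\chi(y)=y$. Put $T=\tau/\eps^2$ and $\mu=a(\eps B_0)b(\eps B_T)\bP$ on $[0,T]$. Then $NX=\rho X(\mu)$, and \eqref{e.janson} bounds the left side by
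\begin{equation}\label{e.tobound}
\eps^d\int_0^1\int\E\big[1-e^{-\theta\rho Y(\mu,S)}\big]\mu(dS)d\theta .
\end{equation}
Note that $\eps^d\mu\le K\eps^db(\eps S_T)\bP$. The latter measure has mass at most $K^2$ and Brownian increments.

Cut $[0,T]$ into slabs $J_k=[kL,(k+1)L]$ and a remainder. Expand $e^{\cR_{[0,T]}}-1$ into the terms $\omega_{ij}$, with the last unit interval shortened if necessary. We group the terms and use the subadditivity of $1-e^{-x}$. By Lemma~\ref{l.frac} and \eqref{e.scales}, the terms whose two unit intervals lie in different pieces contribute to \eqref{e.tobound} at most
\[
CC_q\rho^{q-1}\eps^{-2}\sum_{n\ge1}\min(n/L,1)\,n^{-d(q_0-1)/2}\les C_q\rho^{q-1}\eps^{-2}L^{-\gamma}=o(1).
\]
The terms inside the remainder contribute $O(L\rho^{q_0-1})=o(1)$.

The terms inside $J_k$ add up to $\int M_{[0,T]}(e^{\cR_{J_k}}-1)d\mu$. By Jensen's inequality, their contribution can only grow if we average out the noise outside $J_k$. This replaces them by
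\[
Y^{(k)}=\int a_k(\eps B_{kL})\,b_k(\eps B_{(k+1)L})\,M_{J_k}\big(e^{\cR_{J_k}}-1\big)d\bP,\qquad a_k=P_{\eps^2kL}a,\quad b_k=P_{\tau-\eps^2(k+1)L}b .
\]
The restriction of $S$ to $J_k$ has the weight $a_k(\eps S_{kL})b_k(\eps S_{(k+1)L})\bP$. Each slab contributes at most $K^2L\psi_L(K^2\rho)\les L\eps^2$. So the slabs within $\delta/\eps^2$ of $0$ or $T$ contribute $O(\delta)$ in total.

For the other slabs, $a_k$ and $b_k$ have Lipschitz constants $\les\delta^{-1/2}$. Let $x=\eps S_{(k+1)L}$. If $S$ and $B$ are tame and $\cR_{J_k}\ne0$, then $\eps S$ and $\eps B$ stay within $3\eps L^2=o(1)$ of $x$. By \eqref{e.tame}, $Y^{(k)}$ is therefore at most $a_k(x)b_k(x)+o(1)$ times a copy of $Y_L$, up to an error of mean $O(\eps^\infty)$. By \eqref{e.rv}, the slab contributes at most
\[
\int_0^1\!\int_{\R^d}b_k\,(a_k+o(1))\,L\psi_L\big(\theta\rho(a_kb_k+o(1))\big)dx\,d\theta+O(\eps^\infty)=L\eps^2\Big(\frac1p\int_{\R^d}(a_kb_k)^pdx+o(1)\Big).
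\]
The sum over $k$ is a Riemann sum for $\Gamma_\tau(a,b)$. Let $\eps\to0$ and then $\delta\to0$.
\end{proof}

We also need the mean of $X$. Put $\bar\chi(y)=\E\chi(yZ_\infty)$, which again belongs to $\mathcal X$. For fixed $\tau>0$, Lemma~\ref{l.homog} and time reversal give
\begin{equation}\label{e.mean1}
\E\chi(\cS_\tau a(x))=\bar\chi(P_\tau a(x))+o(1),
\end{equation}
uniformly in $x$ and $0\le a\le K$. Moreover, for all $\tau$ and $\eps$, the bound $\cS_\tau a\le Ku_\eps(\tau,\cdot)$ implies
\begin{equation}\label{e.mean2}
\E[\cS_\tau a(x)\wedge K']\ge P_\tau a(x)-\delta_{K,K'},\qquad \delta_{K,K'}:=\E(KZ_\infty-K')_+ .
\end{equation}
For fixed $K$, we have $\delta_{K,K'}\to0$ as $K'\to\infty$.

\section{The upper bound}\label{s.upper}

Fix $\pi$ with $\bar I(\pi)<c<\infty$. There are $\eps_n\to0$ and neighborhoods $U_n$ shrinking to $\pi$ with $\Pb[\pi_{\eps_n}\in U_n]\ge e^{-cN}$. Let $\Pb_n$ be $\Pb$ conditioned on this event. Then $\pi_{\eps_n}\to\pi$ under $\Pb_n$, and, by Markov's inequality,
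\begin{equation}\label{e.transfer}
\E e^{N\xi_n}\le e^{o(N)}\quad\Longrightarrow\quad\Pb_n[\xi_n>c']\to0\ \text{ for all }c'>c .
\end{equation}
We write $\xi_n\succeq\xi_n'$ if $(\xi_n'-\xi_n)_+\to0$ in $\Pb_n$-probability. In this section $u_t=u_{\eps_n}(t,\cdot)$, subscripts denote time, and $\langle\cdot,\cdot\rangle$ is the pairing on $\R^d$. Let
\[
v^K_t(x)=\int(y\wedge K)\,\pi_{t,x}(dy),\qquad v=\lim_{K\to\infty}v^K\in[0,\infty].
\]

\subsection{Local equilibrium}

\begin{lemma}\label{l.loceq}
We have $\pi=\pi^{\log v}$. Moreover, for every $K$ and $b\in L^1(\Lambda)$,
\begin{equation}\label{e.strong}
\E_n\int_0^1\big|\langle b_t,u_t\wedge K-v_t^K\rangle\big|dt\to0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $0\le b\in C_c(\R^d)$, let $\chi\in\mathcal X$ be bounded, and let $0<s<t<1$. Apply Proposition~\ref{p.step} conditionally on the noise up to the macroscopic time $s$, with initial data $u_s\wedge K$ and test function $(t-s)^{-1/p}b$. The corresponding $\Gamma_{t-s}$ is at most $K^p\int b^p$. The solution is monotone in its initial data, so \eqref{e.mean1} and \eqref{e.transfer} give
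\begin{equation}\label{e.pair}
\langle b,\chi(u_t)\rangle\succeq\big\langle b,\bar\chi(P_{t-s}(u_s\wedge K))\big\rangle-C_{K,b}(t-s)^{1/p}.
\end{equation}
All the terms are bounded, so such relations can be integrated in $s$, $t$ or $x$.

First take $\chi(y)=y\wedge K'$, for which $\bar\chi(y)\ge y-\delta_{K,K'}$ on $[0,K]$. Average over $s\in(t-\tau,t)$. The resulting lower bound is a continuous function of $\pi_{\eps_n}$, whence
\[
\langle b,u_t\wedge K'\rangle\succeq\frac1\tau\int_{t-\tau}^t\langle P_{t-s}b,v_s^K-\delta_{K,K'}\rangle ds-C_{K,b}\tau^{1/p}.
\]
Let $\tau\to0$ and use the Lebesgue differentiation theorem. For almost every $t$, we get
\begin{equation}\label{e.onesided}
\langle b,u_t\wedge K'\rangle\succeq\langle b,v_t^K-\delta_{K,K'}\rangle,
\end{equation}
first for a countable dense set of $b$, and hence for all $0\le b\in L^1(\R^d)$.

Next, use \eqref{e.onesided} at time $t-\tau$ with $b=G_\tau(x-\cdot)$, and insert it into \eqref{e.pair} with $K'$ in place of $K$. For almost every $t>\tau$,
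\[
\langle b,\chi(u_t)\rangle\succeq\big\langle b,\bar\chi(P_\tau v^K_{t-\tau})-\delta_{K,K'}\big\rangle-C_{K',b}\tau^{1/p}.
\]
Along a suitable sequence $\tau\to0$, we have $P_\tau v^K_{t-\tau}\to v_t^K$ in $L^1_{\rm loc}(\R^d)$ for almost every $t$. We take this limit, then $K'\to\infty$, and then $K\to\infty$, to obtain
\begin{equation}\label{e.dom}
\langle b,\chi(u_t)\rangle\succeq\langle b,\bar\chi(v_t)\rangle\quad\text{for almost every }t .
\end{equation}
Integrating in $t$ over arbitrary intervals, we see that $\int\chi\,d\pi_{t,x}\ge\E\chi(v_t(x)Z_\infty)$ almost everywhere. Letting $\chi$ range over a countable dense family shows that $\pi_{t,x}$ stochastically dominates the law of $v_t(x)Z_\infty$. If $v_t(x)<\infty$, the two laws have the same finite mean, so they coincide. If $v_t(x)=\infty$, both are $\delta_\infty$, since $Z_\infty>0$. This proves $\pi=\pi^{\log v}$.

It follows that the time integrals of the two sides of \eqref{e.dom} have the same limit. Together with \eqref{e.dom}, this gives $\E_n\int_0^1|\langle b,\chi(u_t)-\bar\chi(v_t)\rangle|dt\to0$. Take $\chi(y)=y\wedge K$, and approximate a general $b\in L^1(\Lambda)$ by step functions of time, to get \eqref{e.strong}.
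\end{proof}

\subsection{Proof of Proposition~\ref{p.upper}}

Fix $A\ge1$ and let $w=v\wedge A$, extended by $1$ to $t\le0$. We must show that $I_0(w)\le c$.

Let $b\ge0$ be bounded and measurable, with compact support in $(-\infty,1-\tau)\times\R^d$. Put $w^K=w\wedge v^K$ and $a_t=(w_t^K/v_t^K)(u_t\wedge K)$ for $t>0$, with $0/0=0$. For $t\le0$, put $a_t=w_t^K=1$. Then $a_t$ is adapted, and $a_t\le u_t\wedge K$ for $t\ge0$. For $-\tau<t<1-\tau$, define
\[
\xi_t=\big\langle b_t,P_\tau a_t-\delta_{K,K'}-u_{t+\tau}\wedge K'\big\rangle-\Gamma_\tau(a_t,b_t).
\]
By Proposition~\ref{p.step} and \eqref{e.mean2}, the conditional expectation of $e^{N\xi_t}$ given the past at time $t\vee0$ is at most $e^{o(N)}$, uniformly in $t$. For $t<0$, we use here that $\Gamma_{t+\tau}(1,b_t)\le\Gamma_\tau(1,b_t)$. Multiply these bounds over the finitely many $t\in t_0+\tau\Z$, and apply Jensen's inequality to the average over $t_0\in(0,\tau)$. This gives
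\[
\E\exp\Big\{\frac N\tau\int\xi_tdt\Big\}\le e^{o(N)}.
\]
By \eqref{e.strong}, $P_sa_t(x)\to P_sw_t^K(x)$ in $L^1(dt\otimes\Pb_n)$, for every $s>0$ and $x$. Thus \eqref{e.transfer} and dominated convergence yield
\[
\frac1\tau\int_{-\tau}^{1-\tau}\Big(\big\langle b_t,P_\tau w^K_t-\delta_{K,K'}-v^{K'}_{t+\tau}\big\rangle-\Gamma_\tau(w_t^K,b_t)\Big)dt\le c .
\]
Apply this to $b_t\1_{v_{t+\tau}\le A}$ instead of $b_t$, and let $K'\to\infty$ and then $K\to\infty$. On the set $\{v_{t+\tau}>A\}$ we have $P_\tau w_t-w_{t+\tau}\le0$, and $\Gamma_\tau$ is monotone in $b$. So the indicator can be removed:
\[
\frac1\tau\int_{-\infty}^{1-\tau}\langle b_t,P_\tau w_t-w_{t+\tau}\rangle dt\le c+\frac1\tau\int_{-\tau}^{1-\tau}\Gamma_\tau(w_t,b_t)dt .
\]
For $0\le b\in C_c^\infty((-\infty,1)\times\R^d)$, we let $\tau\to0$ and find
\[
\mathcal L(b):=\iint w\,(\partial_t+\tfrac12\Delta)b\le c+\frac1p\int_\Lambda(wb)^p .
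\]
Optimizing over multiples of $b$ gives $\mathcal L(b)\le(p'c)^{1/p'}\|wb\|_{L^p(\Lambda)}$. The right side is the maximum of $\int_\Lambda fwb$ over the convex, weakly compact set $\{f\ge0:\cJ(f)\le c\}\subset L^{p'}(\Lambda)$. By the minimax theorem, a single $f$ in this set satisfies $\mathcal L(b)\le\int_\Lambda fwb$ for all such $b$. This says that $(\partial_t-\frac12\Delta+f\1_\Lambda)w\ge0$, and so $I_0(w)\le c$. \qed

\section{The lower bound}\label{s.lower}

\subsection{Reduction to simple profiles}

Let $0<t_1<\dots<t_r<1$ and $0\le g_i\in C_c(\R^d)$. Let $0\le f\in C_c([0,1]\times\R^d)$ vanish for $t$ near each $t_i$. We call the following function a \emph{simple profile}:
\begin{equation}\label{e.simple}
w(t,x)=\bE\Big[e^{-\int_0^tf(s,B_s)ds}\prod_{t_i<t}\big(1+g_i(B_{t_i})\big)\,\Big|\,B_t=x\Big].
\end{equation}

\begin{lemma}\label{l.dense}
If $I(\pi)<c$, then $\pi$ is a limit of measures $\pi^{\log w}$, with $w$ simple and $\cJ(f)<c$.
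\end{lemma}

\begin{proof}
Almost everywhere convergence of profiles implies convergence in $\cY$. By truncation, we may assume that $\pi=\pi^{\log w}$, with $w$ bounded, $(\partial_t-\frac12\Delta+f\1_\Lambda)w\ge0$ and $\cJ(f)<c$. Let $\zeta_\eta$ be a smooth approximate identity supported in $\{0<t<\eta,|x|<\eta\}$, and put
\[
\tilde w=\frac{w*\zeta_\eta+\delta}{1+\delta},\qquad U=\frac{(\partial_t-\frac12\Delta)\tilde w}{\tilde w}.
\]
Then $\tilde w(0,\cdot)=1$, the function $U$ is bounded and Lipschitz, and $U_-\le((f\1_\Lambda w)*\zeta_\eta)/(w*\zeta_\eta+\delta)$. As $\eta\to0$, the last expression tends to $fw/(w+\delta)$ in $L^{p'}(\Lambda)$. Hence we can make $\pi^{\log\tilde w}$ close to $\pi$ while keeping $\cJ(U_-)<c$. Now $\tilde w(t,x)=\bE[\exp\int_0^tU(s,B_s)ds\,|\,B_t=x]$. Cut $U$ off at large $|x|$, replace the integral of $U_+$ by a Riemann sum, and cut $U_-$ off near the times of that sum. The resulting simple profiles converge to $\tilde w$ pointwise.
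\end{proof}

We fix a simple profile $w$ and construct a law of the noise under which it is typical.

\subsection{Removing mass}

Divide microscopic space-time into blocks $c=J_k\times D$, where $J_k=[kL,(k+1)L]$ and the cubes $D$ have side $L^3$. Let $\bP^c$ be the restriction of $\bP$ to the paths on $J_k$ that stay in $D$, at distance at least $1$ from $\partial D$. The variable $X^c=X(\bP^c)$ depends only on the noise in $c$. Let $f_c$ be the value of $f$ at a point of the rescaled block, or zero if the block lies beyond time $\eps^{-2}$. Define
\[
\lambda_c=\rho f_c^{1/(p-1)},\qquad \frac{d\Q^0}{d\Pb}=\prod_c\frac{e^{-\lambda_cX^c}}{\E e^{-\lambda_cX^c}} .
\]
Under $\Q^0$, the blocks are independent. The density is decreasing, so the Harris inequality gives
\begin{equation}\label{e.stochdom}
\E_{\Q^0}F\le\E F\quad\text{for increasing }F\ge0 .
\end{equation}
By the Cameron-Martin theorem, $\E_{\Q^0}M_{J_k}(S)=1-\kappa_k(S)$, where
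\[
\kappa_k(S)=\E_{\Q^0}\Big[1-\exp\Big\{-\sum_{c\subset J_k\times\R^d}\lambda_cY(\bP^c,S)\Big\}\Big]\in[0,1].
\]
Call a point $x$ \emph{good} if it is at distance at least $4L^2$ from the boundary of its cube.

\begin{lemma}\label{l.kill}
Uniformly in $k$ and $x$, we have $\bE[\kappa_k|S_{(k+1)L}=x]\les L\eps^2$. If $x\in D$ is good and $c=J_k\times D$, this expectation equals $L\eps^2(f_c+o(1))$. Furthermore, $H(\Q^0|\Pb)=N(\cJ(f)+o(1))$.
\end{lemma}

\begin{proof}
We use $Y_L$ and $Y_L^\circ$ for the slab $J_k$. Since $\sum_cY(\bP^c,S)\le Y_L$ and $\lambda_c\les\rho$, the first claim follows from \eqref{e.stochdom} and \eqref{e.rv}. If $x$ is good, then $Y(\bP^c,S)\ge Y^\circ_L$, so the other blocks contribute at most $Y_L-Y_L^\circ$. This gives the upper bound $L\psi_L(\lambda_c)+O(\eps^\infty)$. For the lower bound, $\xi=1-e^{-\lambda_cY_L^\circ}$ depends only on the noise in $c$. Hence, for any $\delta>0$,
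\[
\kappa_k(S)\ge\E[e^{-\lambda_cX^c}\xi]\ge e^{-\delta}\,\E\xi-\Pb[\lambda_cX^c>\delta].
\]
The last probability is $\les(\rho L^{3d}/\delta)^{q_0}=o(\eps^2)$, because $q_0>1\ge p-1$. The second claim follows from \eqref{e.rv} and \eqref{e.tame}.

Let $e(\lambda)$ be the mean of $X^c$ under the tilt with parameter $\lambda$ in place of $\lambda_c$. Good points make up a fraction $1-O(1/L)$ of $D$. So the estimates just proved give, uniformly in $\lambda\les\rho$,
\[
e(\lambda)=|\bP^c|-L^{3d+1}\eps^2\big((\lambda/\rho)^{p-1}+o(1)\big).
\]
The entropy of the block is therefore
\[
-\lambda_ce(\lambda_c)-\log\E e^{-\lambda_cX^c}=\int_0^{\lambda_c}(e(\lambda)-e(\lambda_c))d\lambda=L^{3d+1}\rho\eps^2\Big(\frac{f_c^{p'}}{p'}+o(1)\Big).
\]
A rescaled block has volume $L^{3d+1}\eps^{d+2}$, and we sum over the blocks with $f_c\ne0$.
\end{proof}

\subsection{Creating mass}

Fix $\sigma\in(0,1)$ with $\sigma d<d-2/(p-1)$, and let $\ell=\eps^{\sigma-1}$. Let $s_i$ be the left endpoint of the slab that contains $t_i/\eps^2$. Define $\Q$ as the law, under $\Q^0$, of the shifted noise
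\[
\dot W(s,y)+\sum_{i=1}^r\sum_{z\in\ell\Z^d}\alpha_{i,z}\1_{[s_i,s_i+1]}(s)\varphi(z-y).
\]
The shift multiplies the weight of a path by $\Pi_i=\prod_z\Pi_{i,z}$ during $[s_i,s_i+1]$, where
\[
\Pi_{i,z}(B)=\exp\Big\{\beta\alpha_{i,z}\int_{s_i}^{s_i+1}R(B_s-z)ds\Big\}.
\]
We choose $\alpha_{i,z}\ge0$ so that
\begin{equation}\label{e.pulse}
\int(\Pi_{i,z}-1)d\bP=\ell^dg_i(\eps z).
\end{equation}
The left side is continuous in $\alpha_{i,z}$, vanishes at zero, and is at least $c(e^{c\alpha_{i,z}}-1)$. So $\alpha_{i,z}\les\log(1/\eps)$. The shift takes place in blocks that were not tilted, and its squared $L^2$ norm is $\les\eps^{-\sigma d}\log^2(1/\eps)=o(N)$. Therefore
\begin{equation}\label{e.entropy}
H(\Q|\Pb)=N(\cJ(f)+o(1)).
\end{equation}

We have $\Pi_i\le\eps^{-C}$. The paths that move by more than $\log^2(1/\eps)$ during some $[s_i,s_i+1]$, or are not tame in some slab, thus have weight $O(\eps^\infty)$. We disregard them when computing means. On the other paths,
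\begin{equation}\label{e.expand}
\Pi_i=1+\sum_z(\Pi_{i,z}-1),
\end{equation}
and the term indexed by $z$ is carried by paths that stay within $1+\log^2(1/\eps)$ of $z$ during $[s_i,s_i+1]$.

\subsection{The law of large numbers}

\begin{lemma}\label{l.lln}
Let $t\in(0,1)\setminus\{t_i\}$ and $0\le b\in C_c(\R^d)$. Then $\int b\,u_\eps(t,\cdot)\to\int b\,w(t,\cdot)$ in $L^1(\Q)$. Moreover, $\E_\Q u_\eps(t,x)^{q_0}\les1$, uniformly in $x$ and in $t$ bounded away from the $t_i$.
\end{lemma}

\begin{proof}
(i) \emph{The mean.} We show that $\E_\Q u_\eps(t,\cdot)\to w(t,\cdot)$ uniformly, proceeding forward in time. Across a slab without a shift, the mean evolves by the operator
\[
\mathcal K_ka(x)=\bE\big[(1-\kappa_k(B))a(B_{kL})\,\big|\,B_{(k+1)L}=x\big].
\]
It is positive and dominated by $P_L$. Let $w_k=w(\eps^2kL,\eps\,\cdot)$. Between the times $t_i$, the function $w$ is uniformly continuous and is a mild solution of $\partial_tw=\frac12\Delta w-fw$. By Duhamel's formula and Lemma~\ref{l.kill},
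\[
|\mathcal K_kw_k(x)-w_{k+1}(x)|\les L\eps^2\big(o(1)+\1_{x\text{ is not good}}\big).
\]
After a time $L^6$, a Brownian motion is at a good point with probability $1-O(1/L)$, whatever its starting point. So these errors, propagated by the heat semigroup, add up to $o(1)$. An incomplete last slab changes the mean by $o(1)$, as the first bound of Lemma~\ref{l.kill} holds for it with the same proof.

Near $t_i$ there is no tilt, and the mean at time $s_i$ is uniformly close to $w(t_i,\eps\,\cdot)$. By \eqref{e.pulse} and \eqref{e.expand}, in macroscopic variables the shift adds the mass $(\eps\ell)^dg_i(\eps z)(w(t_i,\eps z)+o(1))$ within distance $o(1)$ of each point $\eps z$. A short macroscopic time later, the heat flow has turned these masses into a Riemann sum for $P_{t-t_i}(g_iw(t_i,\cdot))$. This agrees with \eqref{e.simple}, and the induction continues.

(ii) \emph{Moments.} Let $T=t/\eps^2$ and $\Pi=\prod_{t_i<t}\Pi_i$. Under $\Q$, the field $u(T,\cdot)$ has the law that $\bE[M_{[0,T]}\Pi\,|\,B_T=\cdot\,]$ has under $\Q^0$. By \eqref{e.stochdom} and Proposition~\ref{p.mom}(ii), its $L^{q_0}$ norm is $\les\bE[\Pi\,|\,B_T=\cdot\,]$. This is bounded, by the computation in (i) with $f=0$.

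(iii) \emph{Concentration.} Let $\mu=\eps^db(\eps B_T)\Pi\,\bP$, so that $|\mu|\les1$. We apply \eqref{e.vbe} under $\Q^0$, with the blocks as cells. A path that comes close to a block does so in one of $L$ unit time intervals. Hence \eqref{e.stochdom} and Proposition~\ref{p.mom}(ii) give $\E_{\Q^0}X(\mu_c)^{q_0}\les(L|\mu_c|)^{q_0}$. In each slab $\sum_c|\mu_c|\les1$, since a tame path comes close to boundedly many blocks.

Let $n$ be the distance from the slab of $c$ to the nearest $s_i$. The other factors $\Pi_j$ are a macroscopic time away, and have bounded conditional expectations. Using \eqref{e.pulse}, \eqref{e.expand}, and the bound $\sum_z\ell^dG_n(x-z)\les1+\ell^dn^{-d/2}$ for $\ell/2$-separated points $z$, we obtain
\[
|\mu_c|\les\eps^dL^{3d}\big(1+\ell^d(1+n)^{-d/2}\big).
\]
Since $d(q_0-1)>2$, summing over the slabs yields
\[
\sum_c(L|\mu_c|)^{q_0}\le\eps^{-o(1)}\big(\eps^{d(q_0-1)-2}+\eps^{\sigma d(q_0-1)}\big)\to0 .\qedhere
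\]
\end{proof}

\subsection{Proof of Proposition~\ref{p.lower}}

For any event $E$, the entropy inequality reads
\begin{equation}\label{e.entineq}
\Q[E]\log(1/\Pb[E])\le H(\Q|\Pb)+\log2 .
\end{equation}
By \eqref{e.entropy}, a closed set on which $\bar I\ge k$ contains $\pi_\eps$ with $\Q$-probability at most $\cJ(f)/k+o(1)$. Thus every limit point of the law of $\pi_\eps$ under $\Q$ is carried by $\{\bar I<\infty\}$. By Proposition~\ref{p.upper}, it is the law of $\pi^h$ for some random $h$. The moment bound in Lemma~\ref{l.lln} lets us pass to the limit in $\int_\Lambda g\,u_\eps$, for $g\in C_c(\Lambda)$ vanishing near the times $t_i$. Since $\E Z_\infty=1$, the lemma then gives $\int ge^h=\int gw$. So $h=\log w$, and $\pi_\eps\to\pi^{\log w}$ in $\Q$-probability.

If $U$ is an open set containing $\pi^{\log w}$, then \eqref{e.entropy} and \eqref{e.entineq} now show that
\[
\liminf_{\eps\to0}N^{-1}\log\Pb[\pi_\eps\in U]\ge-\cJ(f).
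\]
Lemma~\ref{l.dense} completes the proof of the proposition, and of Theorem~\ref{t.main}. \qed

\begin{remark}
At the end of \cite[Section 5]{DGRZ}, it is asked whether the stationary solution of the KPZ equation is the sum of a Gaussian field with covariance of order $|x|^{2-d}$ and an independent field. Property \eqref{e.ehrhard} rules out an exact decomposition of this kind, already for the one-point law $\log Z_\infty$.

Let $\mu$ be $\bP_0$ on $[0,\infty)$, reweighted by a function of $B_\delta$ so that $B_\delta$ is uniform on a ball of radius $r$. The density is bounded, so $Z_\infty\ge c_{\delta,r}X(\mu)$. We have $\|M_{[0,\delta]}-1\|_1\to0$ as $\delta\to0$. With \eqref{e.spread} below, this shows that $X(\mu)\to1$ in $L^1$ as $\delta\to0$ and $r\to\infty$. Given $k$, we can thus arrange that the concave function in \eqref{e.ehrhard} is at least $0$ at $1$ and at most $-2k$ at $-1$. Then $\Pb[\log X(\mu)\le-y]\le\Phi(-ky)$ for $y\ge1$. As $k$ is arbitrary, $y^{-2}\log\Pb[\log Z_\infty\le-y]\to-\infty$. This is impossible for a variable with an independent non-degenerate Gaussian summand.
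\end{remark}

\appendix

\section{Moments of the partition function}\label{s.mom}

Here we prove Proposition~\ref{p.mom}. The scheme follows the lattice arguments: a large total mass must come from a localized burst \cite{J1,JL1}, and bridge partition functions are controlled by a recursion and by averaging out the middle of the time interval \cite{J2,JL2}.

Let $\square_z=z+[0,1)^d$ for $z\in\Z^d$. For a probability measure $\nu$, let $Z_t^\nu=\int\bE_x[M_{[0,t]}]\nu(dx)$. By convexity, the family of all $Z_t^\nu$ is uniformly integrable. A second moment computation on $[0,T]$ gives
\begin{equation}\label{e.spread}
\|Z^\nu_\infty-1\|_1\le\|Z_\infty-Z_T\|_1+C_T\max_z\nu(\square_z)^{1/2}.
\end{equation}
Let $\cZ_t$ denote the average of $M_{[0,t]}$ over a Brownian bridge. Its law does not depend on the endpoints, by the shear invariance of the noise.

\begin{lemma}\label{l.burst}
Let $q>p_*$. For large $y$, there is an event of probability at least $cy^{-q}$, depending on the noise in $[0,C\log y]\times[-C\log y,C\log y]^d$, on which every initial measure of mass $1$ in $\square_0$ reaches the total mass $y$ by time $C\log y$.
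\end{lemma}

\begin{proof}
Let $m_t(z)$ be the mass in $\square_z$ of the solution started from $\1_{\square_0}$, and let $m_t=\sum_zm_t(z)$, a continuous martingale. We claim that
\begin{equation}\label{e.claim}
\sup_{A>0}A^q\,\Pb\big[\sup\nolimits_{t,z}m_t(z)>A\big]=\infty .
\end{equation}
Suppose not. By \eqref{e.spread} and Doob's inequality, there is $\delta\in(0,1)$ such that $\Pb[\sup_tZ_t^\nu\ge2]\le2^{-q-1}$ whenever $\max_z\nu(\square_z)\le\delta$. Let $\tau_k$ be the hitting time of $2^k$ by $m_t$. Decompose $\{\tau_n<\infty\}$ according to the last $k<n$ with $\max_zm_{\tau_k}(z)>\delta2^k$; note that $k=0$ has this property. The strong Markov property gives
\[
\Pb[\tau_n<\infty]\les\sum_{k<n}(\delta2^k)^{-q}2^{-(q+1)(n-k-1)}\les2^{-qn}.
\]
So $m_t$ is bounded in $L^s$ for all $1<s<q$. Applying Minkowski's inequality, first given the noise after time $1$ and then to the sum over the cubes, we get $\|Z_{t+1}\|_s\le\|\cZ_1\|_s\|Z_t^{G_1}\|_s\les\|m_t\|_s$. This contradicts $q>p_*$, and \eqref{e.claim} follows.

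Consider the kernel of \eqref{e.she} over a unit time, restricted to the bridges that stay within distance $1$ of a straight segment. By Jensen's inequality, its logarithm is bounded below by a continuous Gaussian field. Hence there is $c_0>0$ such that, with probability at least $1/2$, this kernel exceeds $c_0$ on $\square_0\times\square_0$.

Choose $A$ such that the probability in \eqref{e.claim} exceeds $2(c_0A)^{-q}$. Necessarily $c_0A>1$. By monotone convergence, the same bound holds when $t$ ranges over a suitable finite set and the paths are confined to a large ball. Combining the two events gives a trial of bounded duration and range. With probability at least $(c_0A)^{-q}$, it turns any mass in a given unit cube into $c_0A$ times that mass in some unit cube. We start a new trial from the first time and cube at which this happens, and require $\lceil\log y/\log(c_0A)\rceil$ successes in a row.
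\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.mom}(iii)]
Place $n\asymp T\ell^d(\log y)^{-d-1}$ disjoint translates of the box of Lemma~\ref{l.burst} in $[0,T]\times D$. Let $\varrho$ be the probability of the burst event in one box. Consider the solution started from $\1_D$. Its mass in the starting cube of a box, at the starting time of that box, has mean bounded below, because $T\le\ell^2$. It is also dominated by a member of a uniformly integrable family. So it exceeds some $c>0$ with probability at least $c$, independently of the burst in that box.

Let $E_j$ be the event that both this and the burst occur in the $j$-th box. Then $c\varrho\le\Pb[E_j]\le\varrho$, and $\Pb[E_i\cap E_j]\le\varrho^2$ for $i\ne j$. By the second moment method, $\Pb[\bigcup_jE_j]\gtrsim\min(1,n\varrho)$. On this union, the total mass reaches $cy$ by time $T$. By the strong Markov property and uniform integrability, it then exceeds $cy/2$ at time $T$ with a probability bounded below. Since $q>p_*$ is arbitrary, the constants and the logarithm can be absorbed.
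\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.mom}(i)]
Suppose that $p_*<q<1+2/d$. Take $T=\ell^2$ and $y=\ell^{(d+2)/q}\gg\ell^d$ in (iii). Then $\Pb[X>y]\gtrsim1$, which contradicts $\E X=\ell^d$. Thus $p_*\ge1+2/d$ for all $\beta<\beta_c$.

For $\beta<\beta'$, the variable $Z_t(\beta)$ is the image of $Z_t(\beta')$ under the Ornstein-Uhlenbeck operator with correlation $\beta/\beta'$. Gaussian hypercontractivity gives
\[
p_*(\beta)-1\ge(\beta'/\beta)^2(p_*(\beta')-1).
\]
Taking $\beta'\in(\beta,\beta_c)$ shows that $p_*(\beta)>1+2/d$. By definition, $p_*\ge2$ below $\beta_{L^2}$ and $p_*\le2$ above it, and the same display makes both inequalities strict.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.mom}(ii)]
Let $\mathcal A(t)=\|\cZ_t\|_q$, which is at most $e^{Ct}$. Condition on the endpoints and on the path during the $r$ unit intervals. In between, the path consists of bridges that see independent noises. So Minkowski's inequality gives
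\begin{equation}\label{e.mink}
\|X(\mu)\|_q\le C^r\sup_{s\le|J|}\mathcal A(s)^{r+1}\,|\mu| ,
\end{equation}
and it suffices to show that $\mathcal A$ is bounded. Take the bridge from $0$ to $0$, fix $\delta\in(0,1)$, and let $s=(1-\delta)t$. Minkowski's inequality given $\F_s$ yields
\[
\mathcal A(t)\le\mathcal A(\delta t)\,\big\|\bE_0[M_{[0,s]}a(B_s)]\big\|_q,\qquad a=G_{\delta t}/G_t(0).
\]
Here $a\le\delta^{-d/2}$ and $P_sa(0)=1$. By Lemma~\ref{l.homog} and the boundedness of a moment of order greater than $q$, the last norm tends to $\|Z_\infty\|_q$ as $t\to\infty$. This limit does not depend on $\delta$, so iteration gives $\mathcal A(t)\le t^{o(1)}$.

Now apply \eqref{e.vbe} to the bridge measure $\mu$, with the unit cells that lie between the times $\lfloor t/3\rfloor$ and $\lceil2t/3\rceil$. For these cells $|\mu_c|\les t^{-d/2}$ and $\sum_c|\mu_c|\les t$. By \eqref{e.mink},
\[
\big\|\cZ_t-\E[\cZ_t|\mathcal G]\big\|_q^q\le t^{1-d(q-1)/2+o(1)}\to0 .
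\]
Finally, bound the heat kernel over the middle interval by its maximum. This shows that $\E[\cZ_t|\mathcal G]$ is at most $3^{d/2}$ times a product of two independent point-to-line partition functions, which is bounded in $L^q$.
\end{proof}

\section{The region beyond the $L^2$ threshold}\label{s.gap}

The next statement is not used in the proof of Theorem~\ref{t.main}. We adapt the fractional moment criterion of \cite{DGLT}, which was applied to random walks in \cite{BS1}.

\begin{proposition}
If $d\ge5$, then $\beta_{L^2}<\beta_c$.
\end{proposition}

\begin{proof}
Fix $\alpha\in(4/d,1)$ and write $\bE_S$ for the expectation over $S\sim\bP_0$. Let $U_n=\bE_S(\int\omega_{0n}d\bP)^\alpha$. Use \eqref{e.CM}, average out the noise by Jensen's inequality, and bound $e^{r_0}$ by a constant. The density of $B_i$ is at most $i^{-d/2}$, so
\[
\sup_t\E Z_t^{1+\alpha}\les1+\sum_{i\ge1}i^{-d\alpha/2}\sum_{n\ge0}U_n .
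\]
It is enough to show that $\sum_nU_n<\infty$ for some $\beta>\beta_{L^2}$. Put $\Theta_0=1$ and
\[
\Theta_j=\int(e^{r_0}-1)e^{r_1+\dots+r_{j-1}}e^{-|B_j-S_j|}\bP(dB),\qquad j\ge1 .
\]
Let $o_j(\cdot)$ be the oscillation of a path on $[j,j+1]$. Then $e^{r_j}-1\les e^{o_j(S)+o_j(B)-|B_j-S_j|}$. Therefore, under $\omega_{0j}\bP$, the density of $B_{j+1}$ has $L^1$ and $L^\infty$ norms $\les e^{o_j(S)}\Theta_j$. For $l>j$, this gives
\[
\int\omega_{0j}\omega_{ln}d\bP\les(l-j)^{-d/2}\,\Theta_j\,e^{o_j(S)}\int\omega_{ln}d\bP ,
\]
and the three random factors are independent. For $n\ge k\ge1$, we have $\omega_{0n}=\sum_{j<k\le l\le n}\omega_{0j}\omega_{ln}$. Taking $\alpha$-th moments and summing, we get, for every $n_0$,
\[
\sum_{n\le n_0}U_n\le\sum_{n<k}U_n+\vartheta_k\sum_{n\le n_0}U_n,\qquad \vartheta_k=C\sum_{j<k}(k-j)^{1-d\alpha/2}\,\bE_S\Theta_j^\alpha ,
\]
with $C$ locally uniform in $\beta$. Each $\bE_S\Theta_j^\alpha$ is continuous in $\beta$, and $d\alpha/2>2$. Thus $\vartheta_k<1$ for some $k$ and some $\beta>\beta_{L^2}$, provided that $\bE_S\Theta_j^\alpha\to0$ at $\beta=\beta_{L^2}$. We now prove this.

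Let $\mathcal H=\Delta+\beta^2R$. For $\beta<\beta_{L^2}$ we have $e^{t\mathcal H}1\le\E Z_\infty^2$, so $\mathcal H\le0$ on $L^2(\R^d)$. This persists at $\beta=\beta_{L^2}$. By the spectral theorem, $e^{t\mathcal H}$ converges strongly as $t\to\infty$.

The weight in $\Theta_j$ depends only on $B-S$, which has generator $\Delta$. Hence $\bE_S\Theta_j=\langle\chi_0,e^{(j-1)\mathcal H}\chi_1\rangle$ for fixed $\chi_0,\chi_1\in L^2$, and this is bounded. For $j/3\le t\le2j/3$ and any $\delta>0$, the contribution of $\{|B_t-S_t|>\delta\sqrt j\}$ to it is
\[
\big\langle e^{(t-1)\mathcal H}\chi_0,\ \1_{|x|>\delta\sqrt j}\,e^{(j-t)\mathcal H}\chi_1\big\rangle\to0 .
\]
So, under the weighted measure, the increments of $S$ between such times are those of $(B+S)/2$, up to $o(\sqrt j)$. The latter are independent of the weight and have half the usual variance.

Divide $[j/3,2j/3]$ into $m$ equal parts, and let $E$ be the event that the squared increments of $S$ over these parts add up to at most $dj/4$. The typical value of this sum is $dj/3$ under $\bP_0$, and $dj/6$ under the weighted measure. By the law of large numbers, both $\bP_0[E]$ and $\bE_S[\Theta_j;E^c]$ tend to zero as $j\to\infty$ and then $m\to\infty$. H\"older's inequality,
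\[
\bE_S\Theta_j^\alpha\le(\bE_S\Theta_j)^\alpha\,\bP_0[E]^{1-\alpha}+\bE_S[\Theta_j;E^c]^\alpha ,
\]
completes the proof.
\end{proof}

\end{document}
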